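\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}{Corollary}[thm]
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\den}{\operatorname{den}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

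\begin{document}
\title{Maximally twisted discrete singular Radon transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the twisted discrete singular Radon transform along an arbitrary polynomial mapping remains bounded on $\ell^p$, for all $1<p<\infty$, when a supremum over all truncations and all real polynomial phases of a given degree is taken inside the norm. No resonant phases are excluded. This strengthens both theorems of Pierce on twisted operators, and extends the discrete polynomial Carleson theorem to Radon transforms. The proof combines an inverse theorem at a single scale with a random decomposition into almost orthogonal clusters and a vector-valued use of the Ionescu--Wainger theorem.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns discrete singular Radon transforms with an oscillatory factor whose phase may change arbitrarily from one point to the next. The underlying Euclidean operator is
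\[ f\mapsto p.v.\int_{\R^{k_1}} f(x-P(t))K(t)\,dt, \]
where $P$ is a polynomial mapping; see \cite{Stein}. Throughout, $K\in C^1(\R^{k_1}\setminus\{0\})$ is a Calder\'on--Zygmund kernel, normalized so that
\[ |K(t)|+|t||\nabla K(t)|\le |t|^{-k_1},\qquad \Big|\int_{a\le|t|\le b}K(t)\,dt\Big|\le1\quad(0<a<b). \]
We write $e(t)=e^{2\pi it}$.

\subsection{Fixed phases}
Given a polynomial mapping $P:\Z^{k_1}\to\Z^{k_2}$ and a real polynomial $Q$, let
\[ T_{P,Q}f(n)=\sum_{m\ne0}f(n-P(m))K(m)e(Q(m)). \]
Ionescu and Wainger \cite{IW} bounded this operator when $Q=0$, and Pierce \cite[Theorem 1]{Pierce} deduced the general case.

\begin{letterthm}\label{thmA}
For $1<p<\infty$, the norm of $T_{P,Q}$ on $\ell^p(\Z^{k_2})$ is bounded in terms of $p$, $k_1$ and the degrees of $P$ and $Q$.
\end{letterthm}

When $P(m)=m$, Pierce \cite[Theorem 2]{Pierce} also showed that $Q(m)$ may be replaced by a polynomial $Q(n,m)$. This extended an $\ell^2$ theorem of Stein and Wainger \cite{SW}.

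\subsection{Maximal modulations}
Since Theorem \ref{thmA} is uniform in $Q$, one may ask whether the supremum over $Q$ can be moved inside the norm. Define
\[ \Ccal_{P,d}f(n)=\sup_{\deg Q\le d}\ \sup_{r>0}\Big|\sum_{0<|m|\le r}f(n-P(m))K(m)e(Q(m))\Big|. \]
For $P(m)=m$, restricted families of phases were treated by Krause and Roos \cite{KR} and by Krause \cite{Krause}. Recently Fragkos and Krause \cite{FK} removed the restrictions, and also obtained variational bounds. This gives the discrete form of the polynomial Carleson theorem of Lie \cite{Lie} and Zorin-Kranich \cite{ZK}.

\begin{letterthm}\label{thmB}
If $P(m)=m$, then $\Ccal_{P,d}$ is bounded on $\ell^p(\Z^{k_1})$ for $1<p<\infty$.
\end{letterthm}

For curved $P$, the Euclidean problem was introduced by Pierce and Yung \cite{PY}, who excluded phases that resonate with $P$. Certain resonant phases are treated in \cite{Becker} and \cite{HL}. Our main result is the discrete estimate for every $P$, every degree and every $1<p<\infty$.

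\begin{thm}\label{main}
Let $P:\Z^{k_1}\to\Z^{k_2}$ be any polynomial mapping and let $d\ge1$. For $1<p<\infty$,
\[ \|\Ccal_{P,d}f\|_{\ell^p(\Z^{k_2})}\le C_p\|f\|_{\ell^p(\Z^{k_2})}, \]
where $C_p$ depends only on $p$, $k_1$, $d$ and the degree of $P$.
\end{thm}

The following immediate consequence contains both theorems of \cite{Pierce}.

\begin{cor}
Let $Q(n,m)$ be a real polynomial of degree at most $d$ in $m$, whose coefficients are arbitrary functions of $n$. For $1<p<\infty$, the operators
\[ f\mapsto\sum_{0<|m|\le r}f(n-P(m))K(m)e(Q(n,m)), \]
and their limits as $r\to\infty$ whenever these exist, have norm at most $C_p$ on $\ell^p(\Z^{k_2})$.
\end{cor}

The operator $\Ccal_{P,d}$ has many symmetries. For example, when $P(m)=(m,m^2)$ and $d=2$, it is unchanged if $f$ is multiplied by
\[ e(a_1n_1+a_2n_2+a_3n_1^2+a_4(n_1^2+n_2)^2). \]
Two translates of this curve share at most one point, so a direct $TT^*$ argument produces no exponential sum. Instead we prove that polynomial modulations of this kind are the only obstruction to cancellation at a single scale. For this we use theorems of Kravitz, Kuca and Leng \cite{KKL}, of Leng, Sah and Sawhney \cite{LSS}, and of Leng \cite{Leng}. We also use the dual--difference interchange of Peluse and Prendiville \cite{PP}, arranged as in the seminorm smoothing of Frantzikinakis and Kuca \cite{FrK}.

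To sum the scales, we follow Fefferman \cite{Fef} in sorting by density and separating the resulting trees. The separation is done by a random selection akin to the metric partitions of \cite{CKR}. The arithmetic is handled in the manner of Bourgain \cite{Bour}, with a factorization like that in \cite{KR}. The $\ell^p$ argument is motivated by Tao's adelic interpretation \cite{Tao} of the Ionescu--Wainger theorem.

Section \ref{sec_red} contains reductions and an outline. The single scale estimate is proved in Section \ref{sec_single}, and Section \ref{sec_major} collects major arc approximations. We decompose the operator in Section \ref{sec_dec} and bound its parts in Sections \ref{sec_two} and \ref{sec_p}. The proof is completed in Section \ref{sec_sum}.

The letters $c,C$ denote positive constants depending on the dimension and the degrees, and on the Lebesgue exponents where these are present. The symbol $\E$ denotes an average. For a periodic function it denotes the mean value, unless a range is specified. A multiplier $m$ acts by $e(\xi\cdot x)\mapsto m(\xi)e(\xi\cdot x)$, and we use one symbol for the multiplier and its operator. Operator norms without a subscript are taken on $\ell^2$.

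\section{Proof of Theorem \ref{main}: first reductions}\label{sec_red}

\subsection{The method of descent}
Put $k=k_1$ and assume that $d\ge\deg P$. Let
\[ \ga(t)=(t^\al)_{1\le|\al|\le d}\in\Z^D. \]
Multiplying $P$ by a positive integer does not change the norm, so we may assume that $P(0)-P(t)=\mathsf L\ga(t)$ for an integer matrix $\mathsf L$. By monotone convergence we may bound the truncation radii. An estimate for the mapping $-\ga$, applied to $x\mapsto f(n+\mathsf Lx)$ on a large box and summed over $n$, then gives the same estimate for $P$.

A \emph{bump of scale $j$} is a function $\kappa$ supported in $[-2^j,2^j]^k$, of size $O(2^{-jk})$ and Lipschitz constant $O(2^{-j(k+1)})$. For $|t|\ge1$ we may write $K=\sum_{j\ge1}K_j$, where $K_j$ is a bump of scale $j$ with integral zero, supported in $2^{j-2}\le|t|\le2^j$; see \cite[\S4]{Pierce}. For $\theta\in\T^D$ set
\begin{align*}
T_\kappa^\theta f(x)&=\sum_t\kappa(t)e(\theta\cdot\ga(t))f(x+\ga(t)),\qquad T_j^\theta=T_{K_j}^\theta,\\
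\mu_j^\theta f(x)&=\E_{|t|_\infty\le2^j}\,e(\theta\cdot\ga(t))f(x+\ga(t)).
\end{align*}
We omit $\theta$ when it is zero. The maximal function $\Mcal f=\sup_j\mu_j|f|$ is bounded on $\ell^p$ for $p>1$, by \cite{Bour} and \cite{MST}. It controls the difference between sharp and smooth truncations. It therefore suffices to bound
\[ \Ccal f=\sup_\theta\sup_J\Big|\sum_{j\in J}T_j^\theta f\Big|, \]
where $J$ always denotes an interval of integers. We assume that only finitely many $K_j$ are nonzero.

\subsection{Heights}
A \emph{cube} $I$ of scale $j=j(I)\ge0$ is a set $\prod_\al2^{j|\al|}[m_\al,m_\al+1)$ with $m_\al\in\Z$. In sums we identify it with its lattice points. Let $I_j(x)$ be the cube of scale $j$ containing $x$, and let $\E_j$ be the operator of averaging over these cubes. A \emph{box of scale $j$} is an axis-parallel box with sides comparable to $2^{j|\al|}$, and $\lambda B$ is the concentric dilate of $B$. Note that $T_j^\theta f(x)$ depends only on the values of $f$ in $3I_j(x)$.

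For a real polynomial $p$ of degree at most a fixed $d_*$, and a box $B$, define
\[ h_B(p)=\inf q\,\big(1+\operatorname{osc}_B(p-\rho)\big). \]
The infimum is over integers $q\ge1$ and polynomials $\rho$ of degree at most $d_*$ such that $q\rho$ has integer coefficients. The oscillation is taken over the real box. The choice of $d_*$ affects only constants. For $p(t)=\sum p_\al t^\al$ on $[-2^j,2^j]^k$ we use the comparable quantity
\[ h_j(p)=\min_{q\ge1,\ a_\al\in\Z}q\Big(1+\max_{\al\neq0}2^{j|\al|}|p_\al-a_\al/q|\Big), \]
and we put $h_j(\xi)=h_j(\xi\cdot\ga)$ for $\xi\in\T^D$.

Both heights satisfy $h(p\pm p')\le h(p)h(p')$, and they increase with $B$ and with $j$. Write $R_x(t)=R(x+\ga(t))$. For a box $B$ of scale $j$, a lattice point $x\in B$ and $\lambda\ge1$, equivalence of norms on polynomials gives
\beq\label{doubling}
h_{\lambda B}(R)\lesssim\lambda^{d_*}h_B(R),\qquad h_j(R_x)\lesssim h_B(R).
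\eeq
If the sides of $B$ are at least $1$ and are bounded by fixed powers of one another, Weyl's inequality reads
\beq\label{weyl}
|\E_{y\in B}\,e(p(y))|\lesssim h_B(p)^{-c}.
\eeq
For unequal sides, this is the abelian case of the main theorem of \cite{Leng}. Likewise $|\sum_t\kappa(t)e(p(t))|\lesssim h_j(p)^{-c}$ for a bump of scale $j$.

Let $\den\be$ be the order of a rational point $\be\in\T^D$, and put
\begin{gather*}
\Bcal(A)=\{\be:\den\be\le A\},\qquad \Sigma(q,A)=\{\be:q^d\be\in\Bcal(A)\},\\
G(\be)=\E_t\,e(\be\cdot\ga(t)),\qquad \|\xi\|_j=\max_\al2^{j|\al|}\operatorname{dist}(\xi_\al,\Z).
\end{gather*}
We have $\ga(t+u)=\ga(t)+\mathsf A_t\ga(u)$, where $\mathsf A_t$ is a unipotent integer matrix. Apply \eqref{weyl} to $u\mapsto\xi\cdot\ga(b+qu)$, where $|b|_\infty\le q\le2^j$, and invert $\mathsf A_b$. This gives
\beq\label{weylprog}
\Big|\E_{\substack{|t|_\infty\le2^j\\ t\equiv b\ (q)}}e(\xi\cdot\ga(t))\Big|\ge\eta
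\quad\Longrightarrow\quad
\operatorname{dist}\big(\xi,\Sigma(q,C\eta^{-C})\big)\lesssim(q/\eta)^C2^{-j}.
\eeq
We also use the large sieve. If $\phi$ is a trigonometric polynomial with frequencies in $\Bcal(A)$, possibly with values in a Hilbert space, then
\beq\label{sieve}
\sum_{x\in B}|\phi(x)|^2\lesssim|B|\,\|\phi\|^2,\qquad\|\phi\|^2=\sum_\be|\hat\phi(\be)|^2,
\eeq
for every box $B$ with sides at least $A^2$.

\begin{lemma}\label{basic}
Let $B$ be a box of scale $j$ and let $H\ge2$. All polynomials below have bounded degree.

\emph{(a)} For every set $E$, the operators $1_E\mu_j$ and $\mu_j1_E$ have norm $O((|E|/|B|)^c)$.

\emph{(b)} Let $|f|\le1$. Suppose that for at least $|B|/H$ points $x\in B$ there is a polynomial $p_x$ with $h_j(p_x)\le H$ and $|\E_{|t|_\infty\le2^j}f(x+\ga(t))e(p_x(t))|\ge1/H$. Then $|\E_{y\in CB}f(y)e(-\xi\cdot y)|\ge H^{-C}$ for some $\xi$ with $h_j(\xi)\le H^C$.

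\emph{(c)} If $h_j(R_x)\le H$ for at least $|B|/H$ points $x\in B$, then $h_B(R)\le H^C$.
\end{lemma}

\begin{proof}
The set $\{\xi:h_j(\xi)\le A\}$ has measure $O(A^C/|B|)$, and the multiplier of $\mu_j$ is $O(A^{-c})$ outside it. The norms in (a) are therefore $O(A^{-c}+(A^C|E|/|B|)^{1/2})$, and we optimize in $A$.

In (b), the functions $e(p_x-p_x(0))$ can be covered by $H^C$ uniform balls of radius $1/2H$. We may thus assume that $p_x=p$ is fixed. The resulting convolution operator maps $f1_{CB}$ to a function of norm at least $H^{-C}|B|^{1/2}$. Its multiplier is $O((H/A)^c)$ where $h_j(\xi)>A$. Taking $A$ to be a large power of $H$, we obtain (b) from Plancherel's theorem and the measure bound above.

For (c), apply (b) with $f=e(R)$ and $p_x=-R_x$, and then use \eqref{weyl}.
\end{proof}

\subsection{Outline of the decomposition}
After linearizing, we give each pair $(x,j)$ a level $n$. It measures how many nearby points have phases induced by the same global polynomial as the phase at $x$. One scale of level $n$ has norm $O(e^{-n^c})$, and we shall sum the scales on $\ell^2$ with the loss of a power of $n$.

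This gain is too small to absorb the loss in the Ionescu--Wainger theorem. We therefore introduce a second parameter $m$, which measures how many nearby points have the same large primes in their denominators. On $\ell^2$ we gain $2^{-cm}$, and on $\ell^p$ we lose only $n^C2^{\eta m}$ for any $\eta>0$.

\section{Bounding a single scale}\label{sec_single}

Let $\Vcal$ be the space of real polynomials $R$ on $\R^D$, of degree at most $d_1$, such that every $R_x$ has degree at most $d$. The integer $d_1=d_1(k,d)$ is supplied by the next proposition. The space $\Vcal$ is translation invariant and contains the linear forms. For $R\in\Vcal$ define $\dot R$ by
\[ R(x+\ga(t))=R(x)+\dot R(x)\cdot\ga(t). \]
Then
\beq\label{conj}
T_j^{\dot R(x)+\theta}f(x)=e(-R(x))\,T_j^\theta(e(R)f)(x).
\eeq

\begin{prop}\label{single}
Let $I$ be a cube of scale $j$, and let $E\subset I$, $\theta:E\to\T^D$ and $H\ge2$. Suppose that
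\[ \#\{x\in E:h_j(\theta(x)-\dot R(x))\le H\}\le|I|/H\qquad\text{for all }R\in\Vcal. \]
Then $1_E(x)T_j^{\theta(x)}$ and $1_E(x)\mu_j^{\theta(x)}$ have norm $O(\exp(-(\log H)^c))$.
\end{prop}

Suppose that one of these norms is at least $\delta\in(0,1/10)$, and put $N=2^j$. In this section a quantity is \emph{moderate} if it is at most $\exp((\log1/\delta)^{O(1)})$, and \emph{large} if its reciprocal is moderate. \emph{Many} means a large proportion. The implied exponents will change only boundedly many times.

We must find $R\in\Vcal$ such that $h_j(\theta(x)-\dot R(x))$ is moderate on a subset of $E$ of large density in $I$. If $N$ is moderate, then $R=0$ will do. We therefore assume that $N$ exceeds all the moderate quantities that occur.

We often \emph{remove a cutoff} $1_\Om$, where $\Om$ is a box intersected with a residue class of moderate modulus. On a box of scale $j$, such a cutoff is a linear combination of characters with coefficients of moderate total size, plus a bounded error of negligible mean absolute value. The same is true of a box in a product of cyclic groups.

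\subsection{Nilsequences}
We use the terminology of \cite{Leng}. Call a nilsequence $F(g(y)\Gamma)$ on $\Gs/\Gamma$ \emph{moderate} if it has bounded degree, dimension $(\log1/\delta)^{O(1)}$, and moderate complexity and Lipschitz norm. The main theorems of \cite{LSS} and \cite{Leng} give, respectively, the two parts of the following statement.

\begin{letterthm}\label{thmC}
\emph{(a)} A $1$-bounded function on an interval with large $U^s$ norm, where $s=O(1)$, has large correlation with a moderate nilsequence.

\emph{(b)} Let $F(g(t)\Gamma)$ be a moderate nilsequence with large mean on $[-N,N]^k$. Suppose that $\Gs$ has step $s$, and that $F$ has a nonzero frequency $\xi$ of moderate size along the last term $\Gs_{(s)}$ of the lower central series. Unless $N$ is moderate, there are at most $\dim\Gs$ horizontal characters $\eta_i$ of moderate size, with $h_j(\eta_i\circ g)$ moderate, such that $\xi$ vanishes on $(\bigcap_i\ker\eta_i)_{(s)}$.
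\end{letterthm}

Vertical Fourier expansion, and passage to rational subgroups and quotients of moderate height, preserve moderate bounds; see the appendices of \cite{Leng}.

\begin{lemma}\label{nil}
Let $\psi$ be a moderate nilsequence on $\Z^D$, and let $E$ have large density in a box $B$ of scale $j$. If $|\mu_j^{\theta(x)}\psi(x)|$ is large on $E$, then there is a polynomial $R$ of bounded degree such that $h_j(\theta(x)\cdot\ga-R_x)$ is moderate for many $x\in E$.
\end{lemma}

\begin{proof}
Write $\psi(y)=F(g(y)\Gamma)$ and induct on the step $s$ of $\Gs$. By Fourier expansion and the pigeonhole principle, we may assume that $F$ has a vertical frequency $\xi$ of moderate size. If $s=1$, then $\psi$ is a multiple of a polynomial phase $e(-R)$, and \eqref{weyl} applies. If $s\ge2$ and $\xi=0$, we pass to $\Gs/\Gs_{(s)}$.

Otherwise apply Theorem \ref{thmC}(b) on $\Gs\times\R$ to
\[ t\mapsto\big(g(x+\ga(t)),\ \theta(x)\cdot\ga(t)\big). \]
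This is a polynomial sequence for a filtration of bounded degree. We obtain characters $(\eta_i,a_i)$ with $a_i\in\Z$. If some $a_i$ is nonzero, say $a_1$, replace $\eta_i$ by $a_1\eta_i-a_i\eta_1$. In either case $\Gs'=\bigcap\ker\eta_i$ is the projection to $\Gs$ of the original common kernel. Hence $\xi$ vanishes on $\Gs'_{(s)}$, and $h_j((\eta_i\circ g)_x)$ is moderate.

There are moderately many choices for the characters, so we may assume that they do not depend on $x$. By Lemma \ref{basic}(c), $\eta_i\circ g=\sig_i+\rho_i$, where the polynomial $\sig_i$ has moderate size on $CB$ and $\rho_i$ has moderate denominator.

We now factor $g$ as in \cite[\S9]{GT}. Discard dependent characters, and choose rational vectors $X_i$ of moderate height in the Lie algebra, dual to the $\eta_i$. Put $\ep=\exp(\sum\sig_iX_i)$ and $\varpi=\exp(\sum\rho_iX_i)$. Then $g=\ep g'\varpi$, where $g'$ is a polynomial sequence of bounded degree in $\Gs'$.

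Split $CB$ into moderately many sets $\Om$, each a box intersected with a residue class, on which $\ep$ is nearly a constant $\ep_0$ and $\varpi\Gamma=\varpi_0\Gamma$. Here $\ep_0$ and $\varpi_0$ have moderate size. On $\Om$, up to a negligible error,
\[ \psi(y)=F\big(\ep_0\varpi_0\cdot\varpi_0^{-1}g'(y)\varpi_0\,\Gamma\big). \]
Since $\Gs'$ is normal, the right side is a moderate nilsequence on $\Gs'/\Gs'_{(s)}$. Select one $\Om$ by the pigeonhole principle and remove its cutoff. The resulting character only adds a constant to $\theta(x)$, which a linear term in $R$ can absorb. The inductive hypothesis finishes the proof.
\end{proof}

\subsection{Control by box norms}
Choose primes $M_l\in[10N^l,20N^l]$ and put $\X=\prod_\al\Z/M_{|\al|}\Z$. We regard functions on $\X$ as periodic functions on $\Z^D$. For subgroups $Y_1,\dots,Y_m$, the box norm is given by
\[ \|f\|_{Y_1,\dots,Y_m}^{2^m}=\E_{y\in\X}\,\E_{u\in Y_1\times\dots\times Y_m}\Delta_uf(y). \]
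Here $\Delta_u=\Delta_{u_1}\cdots\Delta_{u_m}$ and $\Delta_{u_1}f(y)=f(y+u_1)\overline{f(y)}$. If all $Y_\nu=\X$, this is the $U^m(\X)$ norm. In a product $\prod^\pm_\omega$ over $\omega\in\{0,1\}^m$, the factors with $|\omega|$ odd are conjugated.

A \emph{dual function} is a function
\[ \Psi=\E_{|t|_\infty\le N}\Psi_t,\qquad\Psi_t(y)=g(y-\ga(t))\,e\big(\theta(y-\ga(t))\cdot\ga(t)\big), \]
where $g,\theta$ are defined on $\X$ and $|g|\le1$. Put
\[ \Ncal(f)=\E_{x\in\X}\sup_\theta|\mu_j^\theta f(x)|=\sup_\Psi|\E f\Psi|. \]

For each $l$, the degree $l$ parts of the vectors $\ga(v)$, $v\in\Z^k$, span the coordinates of degree $l$. Fix a basis $w_1,\dots,w_D$ of $\mathbb Q^D$ made of such parts, in order of decreasing degree. Let $Z_i\le\X$ be generated by $w_1,\dots,w_i$. Then $Z_0=0$ and $Z_D=\X$.

We need the following case of \cite[Theorem 1.6]{KKL}.

\begin{letterthm}\label{thmD}
Let $P_1,\dots,P_r\in\Z^D[z]$ have degree $l$, coefficients at most $A$, and distinct nonzero leading coefficients $v_1,\dots,v_r$. Let $f_0,\dots,f_r$ be $1$-bounded and supported in $[1,X]^D$, where $X\ge AN_1^l$ and $N_1\ge C\eta^{-C}$. If
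\[ \Big|\sum_x\E_{1\le z\le N_1}f_0(x)\prod_\nu f_\nu(x+P_\nu(z))\Big|\ge\eta X^D, \]
then $\sum_x\E_u\Delta_uf_0(x)\gtrsim\eta^CX^D$. Here $u$ has $O(1)$ independent entries, each the difference of two uniformly chosen elements of one of the progressions $v_\nu\cdot[-N_1^l,N_1^l]$. The constants depend only on $D,l,r$.
\end{letterthm}

\begin{lemma}\label{pet}
If $|f|\le1$, $f$ is $Z_{i-1}$-invariant and $\Ncal(f)$ is large, then $\|f\|_{Z_i,\dots,Z_i}$ is large, with a bounded number of copies of $Z_i$.
\end{lemma}

\begin{proof}
Let $w=w_i$ be the degree $l$ part of $\ga(v)$. Take a sufficiently big moderate integer $A$, and put $N_1=\lfloor N/A^2\rfloor$. In the average defining $\mu_j^\theta f$, shift $t$ by $(b_0+\dots+b_d)zv$, where $1\le b_\nu\le A$ and $1\le z\le N_1$. The error is $O(1/A)$. Applying the Cauchy--Schwarz inequality in each $b_\nu$ eliminates the phase, which has degree at most $d$. Thus
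\[ \E_x\E_{z}\prod\nolimits^\pm_\omega f(x+\ga(t+b_\omega zv)),\qquad b_\omega=\sum_\nu b_\nu^{\omega_\nu}, \]
is large on average over $t,b^0,b^1$. The $b_\omega$ are distinct except in a proportion $O(1/A)$ of cases. Fix $t$ and distinct $b_\omega$ for which this expression is large in absolute value.

Put $f'=f\circ\mathsf A_t$. The expression equals
\[ \E_y\E_z\prod\nolimits_\omega^\pm f'(y+\ga(b_\omega zv)). \]
Both $f$ and $f'$ are independent of the coordinates of degree greater than $l$, and $f'(y+mw)=f(\mathsf A_ty+mw)$. We may therefore set those coordinates of $\ga$ equal to zero. The polynomials in $z$ then have degree $l$ and leading coefficients $b_\omega^lw$. Subtract one of them from the others, tile $\Z^D$ by translates of $[1,AN^l]^D$, and apply Theorem \ref{thmD} on the many tiles where the average is large.

The resulting differences are all multiples of $w$. As a measure on $\Z w$, the distribution of each has a Fourier transform of $L^1$ norm $O(N_1^{-l})$. Expand these distributions and use the Gowers--Cauchy--Schwarz inequality. For many $x$, the function $m\mapsto f(x+mw)$ then has large $U^s$ norm on an interval of length $O(AN^l)$, for a fixed $s\ge2$. Cut this interval into parts of length at most $M_l/10$, and remove the cutoff. We find that the $U^s(\Z/M_l\Z)$ norm is large for many $x$. By $Z_{i-1}$-invariance, this is the assertion.
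\end{proof}

\subsection{The inductive step}
\begin{lemma}\label{inverse}
Let $f$, $E\subset\X$ and $\theta$ be $Z_i$-invariant, with $|f|\le1$. Suppose that $E$ has large density and that $|\mu_j^{\theta(x)}f(x)|$ is large on $E$. Then:

\emph{(a)} for some polynomial $R$ of bounded degree, $h_j(\theta(x)\cdot\ga-R_x)$ is moderate for many $x\in E$ in a given fundamental box for $\X$;

\emph{(b)} $\|f\|_{U^s(\X)}$ is large for some $s=O(1)$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. For $i=D$ the data are constant, and \eqref{weyl} suffices. Assume the lemma for $Z=Z_i$, and let the data be $Z_{i-1}$-invariant. Note that (b) applies to every $1$-bounded $Z$-invariant function with $\Ncal$ large, since maximizing frequencies may be chosen invariantly.

Form the dual function $\Psi$ from $\theta$ and $g=1_E\,\overline{\operatorname{sgn}\mu_j^{\theta(x)}f(x)}$. Then $\E f\Psi$ is large, hence so is $\Ncal(\overline\Psi)\ge\E|\Psi|^2$. By Lemma \ref{pet}, $\|\Psi\|_{Z,\dots,Z}$ is large. We claim that
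\beq\label{smoothing}
\|\Psi\|_{Y_1,\dots,Y_m,Z}\text{ large}\quad\Longrightarrow\quad\|\Psi\|_{Y_1,\dots,Y_m,\X,\dots,\X}\text{ large},
\eeq
with $s$ copies of $\X$, where $s$ comes from the inductive hypothesis.

Let $c_u$ be the average of $\overline{\Delta_u\Psi}$ over cosets of $Z$. The hypothesis of \eqref{smoothing} says that $\E_{y,u}\Delta_u\Psi(y)c_u(y)$ is large. Expand the factor $\Psi(y+u_1+\dots+u_m)$ as an average over $t$. Every other factor of $\Delta_u\Psi$ is independent of some $u_\nu$. Applying Cauchy--Schwarz in each $u_\nu$ shows that
\[ \E_{u^0,u^1}\E_y\Big(\E_t\prod\nolimits_\omega^\pm\Psi_t\big(y+{\textstyle\sum_\nu}u_\nu^{\omega_\nu}\big)\Big)\prod\nolimits_\omega^\pm c_{u^\omega}(y) \]
is large. The expression in the outer parentheses is a dual function. The other product is $Z$-invariant, so by induction it has large $U^s(\X)$ norm for many $u^0,u^1$.

Fix a suitable $u^1$ and write $u=u^0$. This product is $c_ub_{1,u}\cdots b_{m,u}$, where $b_{\nu,u}$ is $1$-bounded, $Z$-invariant and independent of $u_\nu$. Averaging over $Z$ does not increase the $U^s$ norm. Hence
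\[ \E_u\big\|\overline{\Delta_u\Psi}\,b_{1,u}\cdots b_{m,u}\big\|_{U^s(\X)}^{2^s} \]
is large. Expand this norm, and remove the $b_{\nu,u}$ by Cauchy--Schwarz in each $u_\nu$. This proves \eqref{smoothing}.

Box norms are symmetric in the subgroups, so iterating \eqref{smoothing} shows that a Gowers norm of $\Psi$ on $\X$ is large. The same is true of $\Psi1_\Om$ for some box $\Om$ with sides about $M_{|\al|}/10$. There is a linear map $\Z^D\to\Z$ which is a Freiman isomorphism from $\Om$ onto a subset of density $\gtrsim1$ in an interval. By Theorem \ref{thmC}(a), $\Psi1_\Om$ correlates with a moderate nilsequence on $\Z^D$. Unfold the definition of $\Psi$, remove the cutoff, and apply Lemma \ref{nil}. After a translation by a period, this gives (a).

Finally, apply Lemma \ref{basic}(b) to $fe(R)$, with $p_x=\theta(x)\cdot\ga-R_x$. It shows that $f$ correlates with a polynomial phase on a box of scale $j$. Passing to a small sub-box and removing its cutoff gives (b).
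\end{proof}

\subsection{Proof of Proposition \ref{single}}
The function $N^kK_j$ can be approximated uniformly on $[-N,N]^k$ by a trigonometric polynomial in $t/4N$ of moderate degree. Each frequency changes heights by a moderate factor, so it suffices to treat $\mu_j$.

Take $f$ supported in $3I$, with $\|f\|_2^2=|I|$, on which the operator is large. By Lemma \ref{basic}(a), the part where $|f|>\lambda$ contributes $O(\lambda^{-c}|I|^{1/2})$. We may thus assume that $|f|\le1$. Periodize, and apply Lemma \ref{inverse}(a) with $i=0$. We obtain the required polynomial $R$, of degree at most some $d_1(k,d)$, except that it may not lie in $\Vcal$.

Translate $I$ to the origin, and let $R^+(x,t)$ be the part of $R_x(t)$ of degree greater than $d$ in $t$. Then $h_j(R^+(x,\cdot))$ is moderate for many $x\in I$. By the pigeonhole principle, there is one polynomial $p$ of moderate height with $|\E_{|t|_\infty\le N}\,e(R^+(x,t)-p(t))|\ge1/2$ for many $x$. Square, average over $x\in I$, and apply \eqref{weyl} in all the variables. Give $x_\al$ weight $|\al|$ and each $t_\nu$ weight $1$. We find that the coefficient of each monomial of weight $w$ in $R^+$ lies within a moderate multiple of $N^{-w}$ of a rational with moderate denominator.

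The linear map $R\mapsto R^+$ is rational, preserves weight, and has kernel $\Vcal$. Choose a rational, weight-preserving linear map in the other direction which is a right inverse on its image. Applying this map to $R^+$ gives a polynomial $R_1$ with $R-R_1\in\Vcal$ and $h_I(R_1)$ moderate. By \eqref{doubling}, we may replace $R$ by $R-R_1$. \qed

\section{Approximation on the major arcs}\label{sec_major}

For a bump $\kappa$ of scale $j$, put
\[ V_\kappa f(x)=\int\kappa(t)\tilde f(x+\ga(t))\,dt, \]
where $\tilde f$ is the multilinear interpolation of $f$. This depends only on $f$ in $3I_j(x)$. Its multiplier is a convex combination of the integrals $\int\kappa\,e((\xi+m)\cdot\ga)$, $m\in\Z^D$, and equals $\int\kappa\,e(\xi\cdot\ga)+O(|\xi|)$. By van der Corput's lemma and the support property,
\beq\label{vdc}
|V_\kappa(\xi)|\lesssim\min(1,\|\xi\|_j^{-c}),\qquad \big|V_\kappa(\xi)-{\textstyle\int}\kappa\big|\lesssim\|\xi\|_j.
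\eeq

Call a sequence of multipliers $(\Theta_j)$ \emph{admissible} if, for some $\Theta=O(1)$,
\[ |\Theta_j(\xi)|\lesssim\min(1,\|\xi\|_j^{-c}),\qquad|\Theta_j(\xi)-\Theta(\xi)|\lesssim\|\xi\|_j^c. \]
One example is $1_{\|\xi\|_j\le1}$. Another is $V_{\kappa_j}$, if the bumps $\kappa_j$ of scale $j$ all have the same integral. If these integrals vanish, the tails $\sum_{i\ge j}V_{\kappa_i}$ are also admissible.

We shall use two elementary inequalities:
\beq\label{mart}
\|f-\E_if\|_2^2\lesssim\int|\hat f|^2\min(1,\|\xi\|_i)^2,\qquad
\|\E_if\|_2^2\lesssim\int|\hat f|^2(1+\|\xi\|_i)^{-1/2}.
\eeq
The first follows by comparing $f$ with its translates. For the second, a function $g$ constant on cubes of scale $i$ satisfies $\|g-g(\cdot+ze_\al)\|_2^2\lesssim|z|2^{-i|\al|}\|g\|_2^2$. Hence $\int_{\|\xi\|_i>\lambda}|\hat g|^2\lesssim\lambda^{-1}\|g\|_2^2$, and we use duality.

\subsection{An embedding lemma}
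The matrix Carleson embedding theorem \cite{Katz}, \cite{NPTV} states the following. If $B_I\ge0$ are $\nu\times\nu$ matrices with $\sum_{I'\subset I}B_{I'}\le|I|\,\mathrm{Id}$ for every $I$, then
\beq\label{mce}
\sum_I\langle B_IS_I,S_I\rangle\lesssim\log^2(2\nu)\|S\|_2^2,
\eeq
where $S_I$ is the mean of the vector-valued function $S$ on $I$. It applies to our cubes because halving one side at a time refines them to a binary dyadic system. From now on we write $f_\be(x)=e(-\be\cdot x)f(x)$.

\begin{lemma}\label{embed}
Let $\Sigma\subset\Bcal(A)$ with $A\ge2$, let $L\ge C\log A$ be an integer, and let $(\Theta_j)$ be admissible. Suppose that $c_\be(x)=O(1)$, that $j(x)\ge2L$, and that
\beq\label{testing}
\sum_{\substack{x\in I\\ j(x)\le j(I)+L}}\Big|\sum_{\be\in\Sigma}c_\be(x)v_\be\Big|^2\le\mathfrak a^2|I|\sum_\be|v_\be|^2
\eeq
for all cubes $I$ and vectors $v$. Then
\[ \Big\|\sum_{\be\in\Sigma}c_\be(x)\,\Theta_{j(x)}f_\be(x)\Big\|_2\lesssim(L\mathfrak a+2^{-cL})\|f\|_2. \]
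\end{lemma}

\begin{proof}
Restrict the Fourier transform of each $f_\be$ to $|\xi|_\infty<A^{-2}/2$. The error has norm at most $C|\Sigma|\sum_{j\ge2L}(2^jA^{-2})^{-c}\|f\|_2\lesssim2^{-cL}\|f\|_2$. The restricted functions form a vector $F$ with $\|F\|_2\le\|f\|_2$. Put $S=\Theta F$ and $S_j=\Theta_jF$, and write
\[ S_j=(S_j-\E_{j-L}S_j)+\E_{j-L}(S_j-S)+\E_{j-L}S. \]
Since $\|\xi\|_{j+1}\ge2\|\xi\|_j$, the inequalities \eqref{mart} give
\[ \sum_j\|S_j-\E_{j-L}S_j\|_2^2\lesssim2^{-cL}\|f\|_2^2,\qquad\sum_j\|\E_{j-L}(S_j-S)\|_2^2\lesssim L\|f\|_2^2. \]
For the first term use Cauchy--Schwarz in $\be$. For the second use \eqref{testing} on each cube of scale $j-L$. For the third use \eqref{mce}, whose hypothesis is \eqref{testing}.
\end{proof}

\begin{lemma}\label{cont}
Let $\kappa_j$ be bumps of scale $j$ with integral zero.

\emph{(a)} The operator $\sup_{J\subset[L,\infty)}|\sum_{j\in J}V_{\kappa_j}(1-\E_{j-L})f|$ has norm $O(2^{-cL})$. If $J$ is restricted to single scales, the integrals need not vanish.

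\emph{(b)} The operator $\sup_J|\sum_{j\in J}V_{\kappa_j}f|$ is bounded on $\ell^s(\Z^D;\ell^u)$ for $1<s,u<\infty$.
\end{lemma}

\begin{proof}
Let $\mathbb D_i=\E_{i-1}-\E_i$ for $i\ge1$, and let $\mathbb D_i=0$ otherwise. By \eqref{vdc} and \eqref{mart}, both $V_{\kappa_j}\mathbb D_i$ and $\mathbb D_iV_{\kappa_j}$ have norm $O(2^{-c|i-j|})$. For $i\le j$ this requires no cancellation, so a square function gives the single scale assertion. By Doob's inequality, the maximal partial sums of $\sum_j\mathbb D_{j+l'}V_{\kappa_j}\mathbb D_{j-l}$ have norm $O(2^{-c\max(l,|l'|)})$. Summing over $l\ge L$ and $l'\in\Z$ proves (a).

For (b), let $\varphi_i$ be convolution with the uniform measure on $\{|y_\al|<2^{i|\al|}\}$. Decompose
\[ V_{\kappa_j}=V_{\kappa_j}\varphi_j+\sum_{l\ge1}V_{\kappa_j}(\varphi_{j-l}-\varphi_{j-l+1}), \]
and assign $l=0$ to the first term. For fixed $l$, the tails in $j$ are $2^{-cl}$ times an admissible sequence. By Lemma \ref{embed} with $\Sigma=\{0\}$, the maximal operator has $\ell^2$ norm $O(2^{-cl})$. The $j$th kernel lives at scale $j$, and a translation of scale $i$ changes it by $O(\min(1,2^{i-j+l}))$ in $\ell^1$. The $\ell^\infty$-valued kernel of partial sums thus satisfies H\"ormander's condition with constant $O(l+1)$. Vector-valued Calder\'on--Zygmund theory gives the bound $O(l+1)$ on every $\ell^s(\ell^u)$, and interpolation restores geometric decay.
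\end{proof}

\subsection{The error term operators}
\begin{lemma}\label{approx}
Let $A\ge2$, let $\Sigma(q,A)\subset\Sigma\subset\Bcal(A')$, and let $j_0\ge C\log A'$. For bumps $\kappa_j$ of scale $j$ with integral zero, put
\[ \Ecal_j^\theta f(x)=T^\theta_{\kappa_j}f(x)-\sum_{\be\in\Sigma}G(\be+\theta)e(\be\cdot x)V_{\kappa_j}f_\be(x). \]
Then
\[ \Big\|\sup_{q\theta=0}\ \sup_{J\subset[j_0,\infty)}\Big|\sum_{j\in J}\Ecal_j^\theta f\Big|\Big\|_2\lesssim A^{-c}\log(2q)\|f\|_2. \]
If $J$ is restricted to single scales, the integrals need not vanish.
\end{lemma}

\begin{proof}
The phase $e(\theta\cdot\ga(t))$ is constant on each class $t\equiv b\pmod q$. By averaging over $b$, it suffices to prove the estimate with $T^\theta_{\kappa_j}$ and $G(\be+\theta)$ replaced by
\[ m_j(\xi)=q^k\sum_{t\equiv b}\kappa_j(t)e(\xi\cdot\ga(t)),\qquad G_b(\be)=\E_{t\equiv b}\,e(\be\cdot\ga(t)). \]
Fix a small $\ep>0$ and put $\Sigma_j=\Sigma(q,2^{\lfloor\ep j\rfloor})$. For $j\ge j_0$ we have $\Sigma\subset\Sigma_j\subset\Bcal(2^{2\ep j})$. We claim that
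\beq\label{circle}
m_j(\xi)=\sum_{\be\in\Sigma_j}G_b(\be)V_{\kappa_j}(\xi-\be)+O(2^{-cj}).
\eeq
The terms with $\|\xi-\be\|_j>2^{j/4}$ sum to $O(2^{-cj})$, by \eqref{vdc}. At most one term remains. If one does, split $t$ into classes modulo $q\den\be$ and compare each sum with an integral. If none does, then $h_j(\xi)\gtrsim2^{\ep j}$, and Weyl's inequality gives $m_j(\xi)=O(q^C2^{-c\ep j})$. This proves \eqref{circle}, and its errors are summable over $j\ge j_0$.

It remains to treat those $\be\notin\Sigma$ with $2^{s-1}<\den(q^d\be)\le2^s$, for each $s$ with $2^s>A$. They occur exactly when $j\ge\max(j_0,s/\ep)$. By \eqref{weylprog}, $G_b(\be)=O(2^{-cs})$. Apply Lemma \ref{embed} with $c_\be(x)=G_b(\be)e(\be\cdot x)$ and $L\asymp s+\log2q$. The large sieve gives $\mathfrak a\lesssim2^{-cs}$, and we sum over $s$. For the last assertion, write $\kappa_j$ as a bounded multiple of a bump of integral one, plus a bump of integral zero.
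\end{proof}

These lemmas also apply to the kernels $K_je(\sig\cdot\ga)$, even when $\sig\in[-\frac12,\frac12]^D$ depends on $x$. Indeed, if $\|\sig\|_j\le M$ with $M\ge2$, a Fourier series gives
\beq\label{series}
\begin{gathered}
K_j(t)e(\sig\cdot\ga(t))=K_j(t)+\sum_{m\in\Z^k}c_m\frac{K_j(t)e(m\cdot t/2^{j+2})}{1+|m|},\\
|c_m|\lesssim M^C\min(1,\|\sig\|_j)(1+|m|)^{-k-1}.
\end{gathered}
\eeq
The fractions are bumps independent of $\sig$. The sum of $\min(1,\|\sig\|_j)$ over the scales in question is $O(\log M)$. Using the single scale estimates for these bumps, we see that Lemmas \ref{cont}(a) and \ref{approx} persist with the loss of a factor $M^C$.

\section{The decomposition into levels and clusters}\label{sec_dec}

Fix $1<p<\infty$. Let $\mathfrak C$ be the least constant such that
\beq\label{rwt}
\sum_{x\in E}\Ccal f(x)\le\mathfrak C\,|F|^{1/p}|E|^{1/p'}
\eeq
for all finite sets $E,F$ and all $|f|\le1_F$. It is finite because there are finitely many scales. By the Marcinkiewicz theorem, it suffices to bound $\mathfrak C$ independently of their number, for each $p$.

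Fix nonempty $E,F$ and a function $f$, and choose maximizing $\theta(x)$ and $J(x)$ for $x\in E$. A \emph{piece} is a linear operator
\[ Sg(x)=\sum_{j\in J'(x)}T_j^{\theta(x)}g(x), \]
where $J'(x)\subset J(x)$ is an interval, empty for $x\notin E$. A point is \emph{active} if its interval is nonempty. A \emph{subpiece} is obtained by shrinking the intervals. Put
\[ \Lambda(S)=\sum_{x\in E}|Sf(x)|. \]

\subsection{Levels}
Let $n\ge1$ and $H=2^n$. For a cube $I$ and $R\in\Vcal$, put
\[ E(I,R)=\{x\in E\cap I:h_{j(I)}(\theta(x)-\dot R(x))\le H\}. \]
Call $(I,R)$ \emph{popular} if $|E(I,R)|\ge|I|/H$. Call $(x,j)$ \emph{$n$-structured} if there is a popular $(I,R)$ with $I_j(x)\subset I$ and $h_j(\theta(x)-\dot R(x))\le H$. This property persists when $n$ increases or $j$ decreases. It holds for all large $n$, as one sees by taking $R$ linear. The least such $n$ is the \emph{level} of $(x,j)$.

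The scales of level $n$ at a point form an interval. Proposition \ref{single} gives, for each fixed $j$,
\beq\label{onescale}
\big\|1_{\{x:\,(x,j)\text{ has level }n\}}T_j^{\theta(x)}\big\|\lesssim e^{-n^c}.
\eeq

\begin{lemma}\label{density}
Let $R\in\Vcal$ and let $I_0$ be a cube. There are $O(2^{-n}|I_0|)$ points $x\in E\cap I_0$ with the following property: for some $j\le j(I_0)$, the pair $(x,j)$ is not $n$-structured and $h_j(\theta(x)-\dot R(x))\le2^n$.
\end{lemma}

\begin{proof}
Consider the maximal cubes $I\subset I_0$ for which $(I,R)$ is popular. They cover $E\cap I_0$, because $h_0\le2$. If $x\in I$ has the stated property, then $j>j(I)$. So the parent $\hat I$ lies in $I_0$, and $x\in E(\hat I,R)$. This set has fewer than $2^{-n}|\hat I|$ points. Sum over the disjoint cubes $I$.
\end{proof}

Given a cube $I_a$, put $\lambda_a(y)=\inf\{\lambda\ge1:y\in\lambda I_a\}$ and $\lambda_a(I)=\sup_I\lambda_a$. We shall use the following observation twice:
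\beq\label{overlap}
\text{if several $3I_a$ share a point, the smallest $I_a$ lies in all the $7I_a$.}
\eeq

\begin{lemma}\label{list}
Let $M=2^{Cn}$, with $C$ a sufficiently large integer. There are a set $\Om_n$ with $|\Om_n|\le2^{-n-1}|E|$ and finitely many pairs $(I_a,R_a)$, with $R_a\in\Vcal$, such that
\beq\label{count}
\sum_a1_{3I_a}\le M,\qquad\sum_a\lambda_a(x)^{-D-1}\le M\quad(x\notin\Om_n).
\eeq
Moreover, each $x\in E\setminus\Om_n$ has an index $a=a(x)$ such that
\beq\label{tree}
I_j(x)\subset I_a,\qquad\|\theta(x)-\dot R_a(x)\|_j\le M
\eeq
whenever $(x,j)$ is $n$-structured.
\end{lemma}

\begin{proof}
Only finitely many cubes occur in popular pairs. Go through them in order of decreasing scale. At each cube $I$, keep selecting popular pairs $(I,R)$ for which at least half of $E(I,R)$ lies outside the sets of all previously selected pairs. The selected cubes satisfy $\sum|I_a|\le2H|E|$. Hence
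\[ \Om_n=\Big\{\sum_a\lambda_a^{-D-1}>CH^2\Big\} \]
has the required size.

Let $x\in E\setminus\Om_n$. Let $j$ be the largest scale at which it is $n$-structured, with witness $(I,R)$. At least half of $E(I,R)$ is covered by selected sets $E(I_a,R_a)$ with $I_a\supset I$. There are $O(H^2)$ of these, so one shares $\gtrsim H^{-3}|I|$ points with $E(I,R)$. At these points $h_{j(I)}(\dot R-\dot R_a)\le H^2$. Lemma \ref{basic}(c) gives $h_I(R-R_a)\le H^C$, and therefore $h_j(\theta(x)-\dot R_a(x))\le H^{C'}$.

Replace each $R_a$ by all the polynomials $R_a(y)+\be\cdot y$ with $\be\in\Bcal(H^{C'})$. This gives \eqref{tree} and the second bound in \eqref{count}. Discard the cubes contained in $\Om_n$. The first bound then follows from \eqref{overlap}.
\end{proof}

Let $S_n$ be the piece formed by the pairs $(x,j)$ of level $n$ with $x\notin\Om_n$ and $j>C_1n^2$. The constant $C_1$ is chosen so that these scales exceed twice each of the parameters $L_1,L_2,L=O(n^2)$ of this section and the next.

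\subsection{Clusters}
\begin{prop}\label{cluster}
There is a subpiece $S$ of $S_n$ with $\Lambda(S_n)\lesssim n\Lambda(S)$ whose active points are partitioned into sets $X_i$, called \emph{clusters}, with the following properties. Here $M'=2^{O(n^2)}$ and $M'\ge M$.

\emph{(a)} Each cluster has a polynomial $R^i\in\Vcal$ such that, for $x\in X_i$ and all its scales $j$,
\[ \theta(x)=\dot R^i(x)+\be_x+\sig_x,\qquad\be_x\in\Bcal(M'),\qquad\|\sig_x\|_j\le M'. \]

\emph{(b)} Every subpiece $U$ of $S$ satisfies $\|U\|\le\max_i\|1_{X_i}U\|+O(1/M)$.
\end{prop}

\begin{proof}
Choose in turn a large power $A_1$ of $M$, a large integer multiple $L_1$ of $\log_2A_1$, and a large integer multiple $L_2$ of $L_1$. Thus $L_2=O(n)$.

\emph{Selection.} For a pair $(x,j)$ of $S_n$ and an index $b$ from Lemma \ref{list}, put
\[ \omega_b(x,j)=h_{I_j(x)}(R_{a(x)}-R_b)^{-1/L_2}\,\lambda_b(I_j(x))^{-D-1}. \]
This is nonincreasing in $j$, and $1\le\sum_b\omega_b\le M$. The conditions $2^l\le\sum_b\omega_b<2^{l+1}$ thus split $S_n$ into $O(n)$ pieces. Keep the one for which $\Lambda$ is largest. Let $[j^-,j^+]$ be its interval at an active point $x$.

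Take a Poisson process of points $(b,u)$, with intensity $2^{-l}\,du$ on $0<u\le C_0$ for each $b$. Here $C_0$ is a large constant. Put
\begin{align*}
P_x&=\{(b,u):u\le\omega_b(x,j^+),\ h_{I_{j^+}(x)}(R_{a(x)}-R_b)\le(2M)^{L_2}\},\\
P_x'&=\{(b,u):u\le C_0\,\omega_b(x,j^-)\}.
\end{align*}
By \eqref{count}, the indices excluded by the height condition contribute at most $1/2$ to $\sum_b\omega_b(x,j^+)$. So $P_x$ has intensity at least $1/2$, while $P_x'\supset P_x$ has intensity at most $2C_0$.

Retain $x$ if $P_x'$ contains exactly one point of the process and that point lies in $P_x$. This has probability at least $e^{-2C_0}/2$. Some outcome therefore retains a fixed proportion of $\Lambda$, and it defines $S$. A cluster consists of the points attached to one $(b,u)$, and its polynomial is $R_b$. Property (a) follows from \eqref{doubling}, \eqref{tree} and the definition of $P_x$.

\emph{Separation.} Let $x,x'$ lie in different clusters, with scales $j\ge j'$. Put $I=I_j(x)$ and $I'=I_{j'}(x')$. We claim that
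\beq\label{sep}
3I\cap3I'\ne\emptyset\quad\Longrightarrow\quad h_{I'}(R_{a(x)}-R_{a(x')})\ge2^{L_2}.
\eeq
Let $x$ be attached to $(b,u)$. This point is not in $P'_{x'}$, and $I'\subset7I$. Hence
\[ C_0\,\omega_b(x',j')<u\le\omega_b(x,j)\le C\,h_{I'}(R_{a(x)}-R_b)^{-1/L_2}\lambda_b(I')^{-D-1}. \]
With $C_0=2C$ this gives $h_{I'}(R_{a(x')}-R_b)\ge2^{L_2}h_{I'}(R_{a(x)}-R_b)$. Submultiplicativity proves \eqref{sep}.

\emph{Orthogonality.} Let $X_{i,a}=\{x\in X_i:a(x)=a\}$. Let $O_{i,a}\subset3I_a$ be the union of the sets $3I_j(x)$ over its points and their scales. For fixed $a$, the sets $O_{i,a}$ are disjoint by \eqref{sep}. Their total overlap is thus at most $M$.

For $x\in X_{i,a}$ put $\kappa=K_je(\sig\cdot\ga)$, where $\sig\in[-\frac12,\frac12]^D$ represents $\theta(x)-\dot R_a(x)$. Define $\tilde U$ by replacing each term $T_j^{\theta(x)}g(x)$ of $U$ with
\[ e(-R_a(x))\sum_{\be\in\Bcal(A_1)}G(\be)e(\be\cdot x)\,V_\kappa\E_{j-L_1}\big[(e(R_a)g)_\be\big](x). \]
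By \eqref{conj}, \eqref{series} and Lemmas \ref{cont}(a) and \ref{approx},
\[ \|1_{X_{i,a}}(U-\tilde U)\|\lesssim M^C(A_1^{-c}+A_1^C2^{-cL_1})\le M^{-2}. \]
On $X_{i,a}$ both operators depend only on $g$ in $O_{i,a}$. Hence $\|U-\tilde U\|\lesssim1/M$, and it suffices to prove (b) for $\tilde U$.

We have
\[ \tilde U^*(1_{X_{i,a}}g)(y)=\sum_\be e(\be\cdot y-R_a(y))\,v_{i,a,\be}(y). \]
Here $\|v_{i,a,\be}\|_2\le M^C\|1_{X_{i,a}}g\|_2$, by \eqref{series} and Lemmas \ref{embed} and \ref{cont}. The function $v_{i,a,\be}$ is a linear combination of indicators of cubes. Each of these cubes has scale $j-L_1$ and lies in $3I_j(x)$, for some $x\in X_{i,a}$ and some scale $j$ of $x$.

Consider two such functions $v,v'$ from different clusters, and let $R$ be the difference of their phases. Discard any cube of either function that meets no cube of the other. This does not change $v\overline{v'}$. Any two intersecting cubes are nested, so by \eqref{sep} and \eqref{doubling} every remaining cube $I$ satisfies
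\[ h_I(R)\ge2^{L_2-CL_1}\ge2^{L_2/2}. \]
Partition the union of these cubes into maximal cubes $I''$ with $h_{I''}(R)<2^{L_2/2}$. This is possible because heights at scale zero are bounded. On each $I''$ the function $v\overline{v'}$ is constant, and $h_{I''}(R)\gtrsim2^{L_2/2}$ by maximality. By \eqref{weyl},
\[ \Big|\sum v\overline{v'}e(R)\Big|\lesssim2^{-cL_2}\sum|v||v'|. \]
At any point at most $MA_1^C$ of the functions $v_{i,a,\be}$ are nonzero. The terms of $\|\tilde U^*g\|_2^2$ involving different clusters therefore total $O(2^{-cL_2}(MA_1)^C\|g\|_2^2)$. This is $O(M^{-2}\|g\|_2^2)$, which proves (b).
\end{proof}

\section{Bounding the final operators on $\ell^2$}\label{sec_two}

Fix $n$, and let $S$ be given by Proposition \ref{cluster}. Let $A$ be a large power of $M'$, let $L=O(n^2)$ be a large integer multiple of $\lceil\log_2A\rceil$, and let $z$ be a large power of $L$. For a rational point $\be$, let $r(\be)$ be the product of the primes greater than $z$ that divide $\den\be$. A \emph{class} is a set $\{x\in X_i:r(\be_x)=r\}$.

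For $x$ in a class $Y$, put
\[ \delta(x,j)=\sup_{I\supset I_j(x)}|Y\cap I|/|I|. \]
Let $m_*=\log_2M$. For $0\le m<m_*$, let $S_{n,m}$ be the subpiece of $S$ on which $2^{-m-1}<\delta(x,j)\le2^{-m}$. Let $S_{n,m_*}$ contain the remaining scales.

A scale $j$ of $S_{n,m}$ at $x$ is \emph{interior} if $\|\sig_x\|_j\le1/M$ and $j-L$ is also a scale of $S_{n,m}$ at $x$. The interior scales form a piece $S_{n,m}^\circ$. Since $\|\sig_x\|_j\le M'$, only $O(n^2)$ scales at each point are not interior. Thus $S_{n,m}-S_{n,m}^\circ$ is a sum of $O(n^2)$ \emph{thin} pieces, meaning pieces with at most one scale at each point.

\subsection{Bounding the Gauss sum operator}
For $x\in X_i$ and a trigonometric polynomial $\phi$ with frequencies in $\Bcal(A)$, put
\[ \Acal\phi(x)=\E_t\,\phi(x+\ga(t))e(\be_x\cdot\ga(t))=\sum_\be G(\be+\be_x)\hat\phi(\be)e(\be\cdot x). \]

\begin{lemma}\label{gauss}
Let $I$ be a cube of scale at least $L$, and let $Z\subset I\cap X_i$. Let $\mathfrak a$ be the least constant with $\sum_Z|\Acal\phi|^2\le\mathfrak a^2|I|\|\phi\|^2$ for all such $\phi$. Then $\mathfrak a\lesssim1$. Moreover:

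\emph{(a)} if each $x\in Z$ has a scale $j\le j(I)$ of level $n$ with $\|\sig_x\|_j\le2^{n/3}$, then $\mathfrak a\lesssim e^{-n^c}$;

\emph{(b)} if $m\le m_*$ and each class has at most $2^{-m}|I|$ points in $Z$, then $\mathfrak a\lesssim2^{-cm}$.
\end{lemma}

\begin{proof}
Applying \eqref{sieve} to translates of $I$ gives
\beq\label{trivial}
\sum_{x\in I}\E_t|\phi(x+\ga(t))|^2\lesssim|I|\|\phi\|^2,
\eeq
so $\mathfrak a\lesssim1$.

In (a) we may assume that $n$ is large. Let $R\in\Vcal$. If $x\in Z$ and $h_{j(I)}(\be_x-\dot R(x))\le2^{n/3}$, then
\[ h_j(\theta(x)-\dot R^i(x)-\dot R(x))\le2^{n-1} \]
at a scale which is not $(n-1)$-structured. By Lemma \ref{density}, there are $O(2^{-n}|I|)$ such points. Proposition \ref{single} now gives $\|1_Z\mu_{j(I)}^{\be_x}\|\lesssim e^{-n^c}$. Comparing each periodic exponential sum with its mean, we have
\[ \Acal\phi(x)=\mu_{j(I)}^{\be_x}\phi(x)+O(A^C2^{-L}\|\phi\|). \]
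Together with \eqref{sieve} on $3I$, this proves (a).

For (b), put $\chi_\be(t)=e(\be\cdot\ga(t))$. On periodic functions of $t\in\Z^k$, let $\mathsf P_r$ be the orthogonal projection onto the characters $e(\zeta\cdot t)$ with $r(\zeta)=r$. For $\be\in\Bcal(A)$ write
\[ \be=\be_0+\sum_{\pi\mid r(\be)}\be_\pi, \]
where $\den\be_\pi$ is a power of the prime $\pi$ and $r(\be_0)=1$. By the Chinese remainder theorem, $\mathsf P_r\chi_\be=0$ unless $r\mid r(\be)$. In that case
\[ \mathsf P_r\chi_\be=\chi_{\be_0}\prod_{\pi\mid r}\big(\chi_{\be_\pi}-G(\be_\pi)\big)\prod_{\pi\mid r(\be)/r}G(\be_\pi). \]
Weyl's inequality gives $|G(\be_\pi)|\le\pi^{-\ep}$ for a fixed $\ep>0$, as $\pi>z$. There are at most $L\le z^{\ep/2}$ primes involved. Consequently
\beq\label{components}
\|\mathsf P_{r(\be)/u}\chi_\be\|_\infty\le3u^{-\ep}\quad(u\mid r(\be)),\qquad\sum_{u\mid r(\be),\ u>U}u^{-\ep}\le3U^{-\ep/2}.
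\eeq

Expand
\[ \Acal\phi(x)=\sum_{u\mid r(\be_x)}\E_t\,\phi(x+\ga(t))\,\mathsf P_{r(\be_x)/u}\chi_{\be_x}(t). \]
By \eqref{trivial} and \eqref{components}, the terms with $u>U_1$ contribute $O(U_1^{-\ep/2})$ to $\mathfrak a$. Fix $u\le U_1$. On $Z_r=\{x\in Z:r(\be_x)=ur\}$, split $\phi=\phi_r+\phi_r'$. Here $\phi_r$ contains the frequencies with $r(\be)=rv$ for an integer $v\le U_2$. Then $\sum_r\|\phi_r\|^2\le U_2\|\phi\|^2$.

Comparing again with a finite average, we see that the term with $\phi_r$ is at most
\[ 3\mu_{j(I)}|\phi_r|(x)+O(A^C2^{-L}\|\phi_r\|). \]
By Lemma \ref{basic}(a) and \eqref{sieve}, its square summed over $x\in Z_r$ and over $r$ is $O(2^{-cm}U_2|I|\|\phi\|^2)$.

The term with $\phi_r'$ is at most the mean square norm in $t$ of
\[ \sum_\be\hat\phi_r'(\be)e(\be\cdot x)\mathsf P_r\chi_\be(t). \]
By the Hilbert-valued form of \eqref{sieve}, its square summed over $x\in I$ and over $r$ is at most
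\[ C|I|\sum_\be|\hat\phi(\be)|^2\sum_{v\mid r(\be),\ v>U_2}v^{-2\ep}\lesssim U_2^{-\ep}|I|\|\phi\|^2. \]
Altogether,
\[ \mathfrak a\lesssim U_1^{-\ep/2}+U_1\big(2^{-cm}U_2+U_2^{-\ep}\big)^{1/2}. \]
Take $U_2$ to be a small power of $2^m$, and $U_1$ a small power of $U_2$.
\end{proof}

\subsection{Bounding the interior and thin pieces}
\begin{prop}\label{ltwo}
We have
\[ \|S_{n,m}^\circ\|\lesssim n^2\min(e^{-n^c},2^{-cm}). \]
Every thin subpiece of $S$ has norm $O(n^2e^{-n^c})$.
\end{prop}

\begin{proof}
Errors of norm $O(1/M)$ are acceptable. By Proposition \ref{cluster}(b) we may work in one cluster. By \eqref{conj} we may then replace $\theta(x)$ with $\be_x+\sig_x$.

For each possible value $\be'$ of $\be_x$, apply Lemma \ref{approx} to $e(\be'\cdot x)g$, with $q=1$ and $\Sigma=\Bcal(A)+\be'\supset\Bcal(A/M')$. Summing over $\be'$, we see that the replacement
\beq\label{model}
T_\kappa^{\be_x}g(x)\quad\longrightarrow\quad\sum_{\be\in\Bcal(A)}c_\be(x)V_\kappa g_\be(x),\qquad c_\be(x)=G(\be+\be_x)e(\be\cdot x),
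\eeq
has maximal error of norm $O((M')^CA^{-c})=O(1/M')$. By \eqref{series}, this holds for $\kappa=K_je(\sig_x\cdot\ga)$ as well as for $\kappa=K_j$.

On interior scales, replacing $\sig_x$ by zero costs $O(M^{-1}\Mcal g)$. After \eqref{model}, the sum over an interval is a difference of two tails. Apply Lemma \ref{embed} to each tail. If $x$ occurs in the sum \eqref{testing}, then $j(I)$ is at least the smallest scale of $S_{n,m}$ at $x$. Both parts of Lemma \ref{gauss} therefore apply, and the first assertion follows.

Now consider a thin piece with scales $j(x)$, and put $\kappa=K_je(\sig_x\cdot\ga)$. Let $g^j$ be the Fourier restriction of $g$ to
\[ \bigcup_{\be\in\Bcal(A)}\{\xi:\|\xi-\be\|_{j-L}\le1<\|\xi-\be\|_{j+L}\}. \]
Since $j\ge2L$, we have $\sum_j\|g^j\|_2^2\le2L\|g\|_2^2$. By \eqref{onescale}, the functions $g^{j(x)}$ contribute $O(L^{1/2}e^{-n^c}\|g\|_2)$.

Apply \eqref{model} to $g-g^j$. We use the maximal error bound for $g$ and a square sum for the $g^j$. In the term indexed by $\be$, the multiplier acting on $g_\be$ differs from $(\int\kappa)1_{\|\xi\|_{j+L}\le1}$ by
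\[ O\big(2^{-cL}\min(\|\xi\|_j,\|\xi\|_j^{-1})^c\big), \]
for each of the bumps in \eqref{series}. This follows from \eqref{vdc} and the definition of $g^j$. A square sum over $j$ bounds the total of these errors by $O(A^C2^{-cL}\|g\|_2)$. What remains is
\[ \Big(\int K_{j(x)}e(\sig_x\cdot\ga)\Big)\sum_\be c_\be(x)\,\Theta_{j(x)+L}\,g_\be(x),\qquad\Theta_j=1_{\|\xi\|_j\le1}. \]
Apply Lemma \ref{embed} once more. Its testing condition now involves the points with $j(x)\le j(I)$. For those with $\|\sig_x\|_{j(x)}\le2^{n/3}$, use Lemma \ref{gauss}(a). For the others the integral is $O(2^{-cn})$, and the bound $\mathfrak a\lesssim1$ suffices.
\end{proof}

\section{Bounding the final operators on $\ell^p$}\label{sec_p}

We use two transference theorems. Part (a) below is \cite[Corollary 2.1]{MSW}. Part (b) follows from the Ionescu--Wainger theorem for canonical fractions \cite[Theorem 3.3]{KMPWW}.

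\begin{letterthm}\label{thmE}
Let $1<s<\infty$.

\emph{(a)} Let $m$ be a multiplier supported in $|\xi|_\infty<1/2q$, with values in the linear maps between two finite-dimensional Banach spaces. The $\ell^s$ operator norm of $\sum_{q\be=0}m(\xi-\be)$ is at most $C_D$ times the $L^s(\R^D)$ operator norm of $m$.

\emph{(b)} Let $A\ge2$, and let $m$ be a scalar multiplier supported in $|\xi|\le A^{-C_s}$. For every $\eta>0$, the $\ell^s$ operator norm of $\sum_{\be\in\Bcal(A)}m(\xi-\be)$ is $O_{s,\eta}(A^\eta\|\check m\|_{L^1})$.
\end{letterthm}

Part (b) holds with the same bound for $\Sigma(q,A)$, if $m$ is supported in $|\xi|\le q^{-d}A^{-C_s}$. To see this, apply it on each coset of $q^d\Z^D$.

In this section the parameters $A,B,L$ are independent of the earlier ones.

\begin{prop}\label{lp}
Let $B,L\ge2$, and let $U$ be a piece whose active points are partitioned into sets $Y_b$. Suppose that each $Y_b$ has a cube $I_b$, a polynomial $R_b\in\Vcal$ and a positive integer $q_b\le2^L$, with $\sum_b1_{3I_b}\le B$. Suppose also that, for $x\in Y_b$ and all its scales $j$,
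\[ I_j(x)\subset I_b,\qquad\theta(x)=\dot R_b(x)+\be_x+\sig_x,\qquad q_b\be_x=0,\qquad\|\sig_x\|_j\le2^L. \]
Then, for all $1<s<\infty$ and $\eta>0$,
\[ \Lambda(U)\lesssim_{s,\eta}L^2B^\eta|F|^{1/s'}|E|^{1/s}. \]
\end{prop}

\subsection{Product formulation}
Let $1<u<2$, and first let $s=ru$ with $r$ a positive integer. Put $\varrho=\max(|E|/|F|,|F|/|E|)$. Let $A$ be a large integer power of $\lceil BL\varrho\rceil$, and let $i_0$ be a large integer multiple of $\lceil L+\log A\rceil$. The power and the multiple depend on $r$ and $u$. We shall prove that, for every $\eta>0$,
\beq\label{goal}
\Lambda(U)\lesssim_{r,u,\eta}LA^\eta B^{1/u'}|F|^{1/s'}|E|^{1/s}.
\eeq
This implies the proposition at any exponent $s_0$. Indeed, take $u<s_0$ close to $1$. Use $s=u$ if $|E|\le|F|$, and use $s=ru>s_0$ otherwise. For small $\eta$, the change of exponent absorbs the power of $\varrho$ in $A^\eta$.

Put $f^b=e(R_b)f1_{3I_b}$ and use \eqref{conj}. Discarding the scales $j<2i_0$ and replacing $\sig_x$ by zero costs $O(i_0\Mcal f)$, which is acceptable. An error of $\ell^2$ norm $O(LA^{-c}\|f^b\|_2)$ on each $Y_b$ is also acceptable, by the choice of $A$.

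Let $\psi$ be a real smooth function supported in $|\xi|\le1$ and equal to $1$ for $|\xi|\le1/2$. Put $\psi_i(\xi)=\psi(2^{i/2}\xi)$. Suppose that $\Sigma(q_b,A)\subset\Sigma\subset\Bcal(A')$ and $i\ge C\log A'$. Define
\[ W_j(\xi)=\sum_{\be\in\Sigma}(V_{K_j}\psi_i)(\xi-\be). \]
We claim that
\beq\label{factor}
\Big\|\sup_{q_b\theta=0}\ \sup_{J\subset[2i,\infty)}\Big|\sum_{j\in J}(T_j^\theta-\mu_i^\theta W_j)g\Big|\Big\|_2\lesssim LA^{-c}\|g\|_2.
\eeq
By Lemma \ref{approx}, it suffices to compare $G(\be+\theta)V_{K_j}(\xi)$ with $\mu_i(\be+\theta+\xi)\psi_i(\xi)V_{K_j}(\xi)$, for each of the $(A')^{O(1)}$ pairs $\be,\theta$. First,
\[ \mu_i(\be+\theta)-G(\be+\theta)=O((A')^22^{-i}), \]
and Lemma \ref{cont}(b) handles this constant difference. Second,
\[ |\mu_i(\be+\theta+\xi)\psi_i(\xi)-\mu_i(\be+\theta)|\lesssim\min(1,\|\xi\|_i). \]
The product of this with $V_{K_j}(\xi)$ is $O(2^{-c(j-i)})$. Summing over $j\ge2i$ proves \eqref{factor}.

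\subsection{Bound for the large scales}
Let $q_*=\lceil2^{dL}A\rceil!$, and take $\Sigma=\{\be:q_*\be=0\}$ for every $b$. Use \eqref{factor} with $i=i_1=i_0+\lceil C\log q_*\rceil$. Note that $\log i_1\lesssim i_0$.

A convolution operator on $\Z^D$ acts on $\R^D$ with the same norm. By Lemma \ref{cont}(b) and Theorem \ref{thmE}(a), the operator $W_*g=\sup_J|\sum_{j\in J}W_jg|$ is therefore bounded on $\ell^{s'}(\ell^{u'})$. Up to the error in \eqref{factor}, the scales $j\ge2i_1$ are dominated pointwise by
\[ \mu_{i_1}\Big[\Big(\sum_b|W_*f^b|^{u'}\Big)^{1/u'}\Big]. \]
Its $\ell^{s'}$ norm is $O(B^{1/u'}\|f\|_{s'})$, as required.

\subsection{Bound for the small scales}
Every subinterval of $[2i_0,2i_1)$ is a union of dyadic intervals, with at most two of each length. Moreover $\max_\nu|a_\nu|\le\E|\sum_\nu\pm a_\nu|$, where the average is over independent signs. At the cost of a factor $O(\log i_1)$, we may thus replace the intervals at all points by the single range $[2i_0,2i_1)$, and replace $K_j$ by $\pm K_j$ with fixed signs. We discard those $b$ with $j(I_b)<2i_0$, as they had no remaining scales.

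Use \eqref{factor} with $i=i_0$ and $\Sigma=\Sigma_b=\Sigma(q_b,A)$. Put $V=\sum_j\pm V_{K_j}$, and define
\[ W^b(\xi)=\sum_{\be\in\Sigma_b}(V\psi_{i_0})(\xi-\be),\qquad\Pi_b(\xi)=\sum_{\be\in\Sigma_b}\psi_{i_0}(\xi-\be). \]
For $|g|\le1_E$, let $g_b$ be the image of $g1_{Y_b}$ under the adjoint of $\phi\mapsto\mu_{i_0}^{\be_x}\phi(x)$. We must estimate $\sum_b\langle f^b,v_b\rangle$, where $v_b=(W^b)^*g_b$. By H\"older's inequality, \eqref{goal} will follow from
\beq\label{dual}
\|(v_b)\|_{\ell^s(\ell^u)}\lesssim A^\eta\|g\|_s.
\eeq

Put $w_b=\Pi_bg_b$. We first show that
\beq\label{wbound}
\Big\|\sum_b|w_b|\Big\|_s\lesssim\|g\|_s.
\eeq
This holds with $g_b$ in place of $w_b$, because $\sum_b|g_b|\le\mu_{i_0}^*|g|$. Splitting $t$ into classes modulo $q_b$ and using \eqref{weylprog}, we see that $1_{Y_b}\mu_{i_0}^{\be_x}(1-\Pi_b)$ has norm $O(A^{-c})$ on $\ell^2$. By Theorem \ref{thmE}(b), it has norm $O(A^\eta)$ on every $\ell^{s_1}$ with $1<s_1<\infty$. Interpolation and duality give
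\[ \|w_b-g_b\|_s\lesssim A^{-c_s}\|g1_{Y_b}\|_s. \]
Hence $\sum_b1_{3I_b}|w_b-g_b|$ has norm $O(BA^{-c_s}\|g\|_s)$, which is acceptable.

For the parts outside $3I_b$, note that $g_b$ is supported in $2I_b$. The kernels of all the $\Pi_b$ are bounded by $2^{i_0}|\check\psi_{i_0}|$, whose sum over $|y|\ge2^{2i_0-2}$ is $O(1)$. These parts are thus dominated by the convolution of $\sum_b|g_b|$ with one kernel of bounded $\ell^1$ norm. This proves \eqref{wbound}.

Write $w_b(x)=\sum_{\be\in\Sigma_b}e(\be\cdot x)w_{b,\be}(x)$, where $w_{b,\be}$ has frequencies in $|\xi|\le2^{-i_0/2}$. For functions of this form and $y\in\Z^D$, define
\[ \tau_yw_b(x)=\sum_\be e(\be\cdot x)w_{b,\be}(x+y). \]
We claim that, for every sequence of this form and uniformly in $y$,
\beq\label{shift}
\|(\tau_yw_b)\|_{\ell^s(\ell^u)}\lesssim A^\eta\|(w_b)\|_{\ell^s(\ell^u)}.
\eeq
The point is that $\tau_y$ respects products. Since $s=ru$,
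\[ \|(\tau_yw_b)\|_{\ell^s(\ell^u)}^s=\sum_{b_1,\dots,b_r}\|\tau_yw_{b_1}\cdots\tau_yw_{b_r}\|_u^u. \]
Put $q=q_{b_1}\cdots q_{b_r}$. The product $w_{b_1}\cdots w_{b_r}$ has frequencies within $r2^{-i_0/2}$ of $\Sigma(q,A^r)$. The multiplier
\[ \sum_{\be\in\Sigma(q,A^r)}e(y\cdot(\xi-\be))\,\psi_{i_0}\Big(\frac{\xi-\be}{2r}\Big) \]
maps it to $\tau_yw_{b_1}\cdots\tau_yw_{b_r}$. By Theorem \ref{thmE}(b) and the choice of $i_0$, this multiplier has norm $O(A^\eta)$ on $\ell^u$, uniformly in $y$ and $q$. Summing over $b_1,\dots,b_r$ proves \eqref{shift}.

For fixed $x$, the function $y\mapsto\tau_yv_b(x)$ is the image of $y\mapsto\tau_yw_b(x)$ under $V^*$. This operator has a finitely supported kernel, and it is bounded on $\ell^s(\ell^u)$ by Lemma \ref{cont}(b) and duality. Write $v=(v_b)$ and $w=(w_b)$, with norms in $\ell^s(\ell^u)$. Using $v=\tau_{-y}\tau_yv$ and \eqref{shift}, we obtain for all sufficiently large $N$
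\[ \|v\|^s\lesssim A^{\eta s}\,\E_{|y|\le N}\|\tau_yv\|^s\lesssim A^{\eta s}\,\E_{|y|\le2N}\|\tau_yw\|^s\lesssim A^{2\eta s}\|w\|^s. \]
Since $\eta$ is arbitrary, this and \eqref{wbound} give \eqref{dual}. Proposition \ref{lp} follows. \qed

\section{Summing the levels}\label{sec_sum}

Put $\mathfrak N=|F|^{1/p}|E|^{1/p'}$. Choose $0<\vartheta<1$ and $1<s<\infty$ with
\[ \frac1{p'}=\frac\vartheta2+\frac{1-\vartheta}s. \]
The set $\bigcup_n\Om_n$ has at most $|E|/2$ points. Its contribution to \eqref{rwt} is at most $2^{-1/p'}\mathfrak C\mathfrak N$.

At level $n$ we discarded the scales $j\le C_1n^2$. There are also $O(n^3)$ thin pieces. By \eqref{onescale} and Proposition \ref{ltwo}, each of these operators has norm $O(n^2e^{-n^c})$ on $\ell^2$. Each is also dominated by $C\Mcal$. By interpolation they contribute $O(\mathfrak N)$ in total, including the factor $O(n)$ from Proposition \ref{cluster}.

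It remains to estimate $\Lambda(S_{n,m}^\circ)$. First let $m<m_*$. For each class $Y$, take the maximal cubes $I$ with $|Y\cap I|>2^{-m-1}|I|$. Index all the resulting pairs $(Y,I)$ by $b$, and put $Y_b=Y\cap I$ and $I_b=I$. Every active point of $S_{n,m}^\circ$ lies in exactly one $Y_b$, and $I_j(x)\subset I_b$ for all its scales. Moreover $\sum_b|I_b|\le2^{m+1}|E|$.

Let $B=2^m(C_2n)^{4p'}$, with $C_2$ a large constant. The set where $\sum_b1_{7I_b}>B$ has $O((C_2n)^{-4p'}|E|)$ points. By \eqref{rwt}, it contributes $O((C_2n)^{-4}\mathfrak C\mathfrak N)$, with an implied constant independent of $C_2$. Remove this set, and discard the cubes contained in it. By \eqref{overlap}, the remaining cubes satisfy $\sum_b1_{3I_b}\le B$.

Suppose that $r(\be_x)=r$ on $Y_b$. For each prime $\pi$ with $\pi\le z$ or $\pi\mid r$, take the largest power of $\pi$ not exceeding $M'$. Let $q_b$ be the product of these powers. Then $q_b\be_x=0$ on $Y_b$, and $\log q_b\lesssim n^C$. Proposition \ref{lp} bounds the remaining contribution by
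\[ O_\eta\big(n^C2^{\eta m}|F|^{1/s'}|E|^{1/s}\big). \]
For $m=m_*$ the same bound holds. In that case we apply Proposition \ref{lp} to the pairs $(I_a,R_a)$ of Lemma \ref{list}, with $q_a=1$ and $B=M=2^m$.

Take a geometric mean of this bound and the one from Proposition \ref{ltwo}, and choose $\eta$ small. We obtain
\[ \Lambda(S_{n,m}^\circ)\le C'n^Ce^{-\vartheta n^c/2}2^{-cm}\,\mathfrak N+C(C_2n)^{-4}\,\mathfrak C\mathfrak N, \]
where only $C'$ depends on $C_2$. Sum over the $O(n)$ values of $m$, multiply by the factor $O(n)$ from Proposition \ref{cluster}, and sum over $n$. Since $E,F,f$ were arbitrary,
\[ \mathfrak C\le C''+\big(2^{-1/p'}+CC_2^{-4}\big)\mathfrak C. \]
For large $C_2$, the coefficient of $\mathfrak C$ on the right is less than $1$. Thus $\mathfrak C$ is bounded in terms of $p$, $k$ and $d$, and Theorem \ref{main} is proved. \qed

\end{document}
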